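\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[Thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\bi}{\mathbf i}
\newcommand{\bz}{\mathbf z}
\newcommand{\bn}{\mathbf n}
\newcommand{\sF}{\mathsf F}
\newcommand{\sq}{\mathsf q}
\newcommand{\sr}{\mathsf r}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Holonomic systems and complex WKB in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A flow on a space of paths is used to prove that simple WKB solutions of algebraic holonomic systems with a small parameter are resurgent, in any number of variables. We deduce that the pairing of two such solutions is resurgent, as predicted by Kontsevich and Soibelman. We also deduce resurgence of the Rayleigh--Schr\"odinger series of algebraic quantum integrable systems with any number of degrees of freedom.
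\end{abstract}

\section{Introduction}

The subject of this paper is a system of linear PDEs in $n$ complex variables,
\begin{equation}\label{system}
P_1\psi=\dots=P_m\psi=0,\qquad P_l=\sum_\alpha c_{l\alpha}(x,\hbar)\,(\hbar\partial_x)^\alpha ,
\end{equation}
with algebraic coefficients, together with its formal solutions
\begin{equation}\label{wkb}
\psi=e^{S(x)/\hbar}a(x,\hbar),\qquad a=\sum_{k\ge0}a_k(x)\hbar^k .
\end{equation}
The series $a$ usually diverges. For the Schr\"odinger equation in one variable, Voros \cite{V} and \'Ecalle \cite{E} predicted that it is \emph{resurgent}: its Borel transform continues along any path of a given length that avoids a certain finite set (Sec.~\ref{borel}). Our problem is to prove this for arbitrary $n$, both for $\psi$ and for the series obtained from it by integration and by quantization conditions.

\subsection{Holonomic systems and their WKB solutions}

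Let $X$ be an irreducible smooth affine variety with an \'etale map $x=(x_1,\dots,x_n):X\to\C^n$. Every smooth variety is covered by open sets of this kind; one may keep $X=\C^n$ in mind. Let $\cD$ be the algebra of operators as in \eqref{system}, with finitely many terms and with coefficients in $\cO(X)[\hbar]$. The \emph{symbol} of $P_l$ is the function $P_l^0=\sum c_{l\alpha}(x,0)p^\alpha$ on $T^*X$. Let $V\subset T^*X$ be the common zero set of the $P_l^0$.

We call \eqref{system} \emph{holonomic} if $\dim V\le n$. We call it \emph{generically holonomic} if the fiber of $V$ over a generic point of $X$ is finite, which is a weaker condition.

Let $U$ be a connected complex manifold with a local biholomorphism to $X$. A \emph{WKB solution on $U$} is a solution \eqref{wkb} with $S,a_k$ holomorphic on $U$ and $a_0\not\equiv0$. The graph of $dS$ then lies in $V$. We call $\psi$ \emph{simple} if the differentials $dP^0_l$ span an $n$-dimensional space at some point of this graph. Nothing is assumed about the singularities of $V$, its behavior at infinity, or the multiplicities of its other components.

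\subsection{Formulation of the results}

A WKB solution can be multiplied by any series in $\hbar$, so a statement about resurgence must involve a normalization. We normalize by the value at one point.

\begin{Thm}\label{main}
Let $\psi=e^{S/\hbar}a$ be a simple WKB solution on $U$ of a generically holonomic system. Let $x',x''\in U$ and $a_0(x')\ne0$. Then $a(x'',\hbar)/a(x',\hbar)$ is resurgent. More generally, the series
\[
(e^{-S/\hbar}Q\psi)(x'')\big/a(x',\hbar)
\]
is resurgent for every operator $Q$ with coefficients in $\C(X)[\hbar]$ such that the coefficients of $e^{-S/\hbar}Q\psi$ are holomorphic on $U$. The singularities of its Borel transform lie in a finitely generated subgroup of $\C$.
\end{Thm}

The generators of this subgroup are action integrals (Sec.~\ref{labelled}). The points $x',x''$ may be turning points for other sheets of $V$. If $U$ is a covering space, the theorem applies to the monodromy of $\psi$, that is, to Voros symbols in any dimension. Simplicity cannot be dropped. The series $\sum(2k)!\,\hbar^kx^{-2k-1}$ is annihilated by $\hbar\partial\circ x\circ(\hbar^2\partial^2-\hbar)$, and the ratio of its values at two points with different moduli has a divergent Borel transform.

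Next, let $\psi_j=e^{S_j/\hbar}a^{(j)}$, $j=0,1$, be defined near $x^*\in X$. Suppose that $S_0+S_1$ has a nondegenerate critical point at $x^*$, so that the graphs of $-dS_0$ and $dS_1$ meet transversally. The formal stationary phase expansion defines, up to sign, the \emph{pairing} $\langle\psi_0,\psi_1\rangle\in\C[[\hbar]]$:
\[
\int\psi_0\psi_1\,dx=(2\pi\hbar)^{n/2}e^{(S_0+S_1)(x^*)/\hbar}\,\langle\psi_0,\psi_1\rangle .
\]

\begin{Thm}\label{pairing}
Let $\psi_0,\psi_1$ be simple WKB solutions of two holonomic systems, normalized by $a^{(0)}(x^*,\hbar)=a^{(1)}(x^*,\hbar)=1$. Then $\langle\psi_0,Q\psi_1\rangle$ is resurgent for every $Q\in\cD$.
\end{Thm}

By Theorem~\ref{main}, each $\psi_j$ may equally well be normalized at any other point where its leading coefficient is nonzero. Kontsevich and Soibelman \cite{KS2} predict that pairings of suitably normalized quantum wave functions are resurgent. Theorem~\ref{pairing} establishes this on cotangent bundles of any dimension, for wave functions defined by algebraic systems and normalized at a point. In $T^*\C^n$, every transversal intersection of smooth Lagrangians takes the above form after a linear change of polarization.

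Finally, let $H_1,\dots,H_n\in\cD$ be commuting operators. Call $m^*\in T^*X$ a \emph{nondegenerate equilibrium} if all $H_j^0$ and $dH_j^0$ vanish at $m^*$, and the Hessians of the $H^0_j$ span a Cartan subalgebra of the symplectic Lie algebra.

\begin{Thm}\label{integrable}
Suppose that the fiber of $\{H^0_1=\dots=H^0_n=0\}$ over a generic point of $X$ is finite. Then all Rayleigh--Schr\"odinger series of the joint eigenvalues at a nondegenerate equilibrium are resurgent. So is the quantum Birkhoff normal form $\sF(\nu,\hbar)$, for every $\nu\in\C^n$.
\end{Thm}

These series are defined in Sec.~\ref{proofint}. The finiteness assumption holds for Toda and Calogero--Moser systems with any number of particles, because the terms of top degree in $p$ have no common zero except $p=0$. It is automatic if $X=\C^2$ and $H_1$ is a Schr\"odinger operator: the symbol $H_1^0$ is irreducible, and it cannot divide $H_2^0$ since the Hessians are independent. An example is the oscillator
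\[
-\tfrac{\hbar^2}2\Delta+\tfrac12(\omega_1^2x_1^2+\omega_2^2x_2^2)+g(x_1^2+x_2^2)^2,\qquad \omega_1>\omega_2>0 .
\]

The three theorems concern analytic continuation. We do not prove Borel summability, compute Stokes constants, or treat symplectic manifolds other than cotangent bundles.

Our starting point is the work of Getmanenko and Tamarkin \cite{GT}, who continued solutions of the Laplace transformed Schr\"odinger equation in the direction of a cone. Nikolaev \cite{N} proved resurgence for Schr\"odinger equations on curves with simple turning points. Closest in method are the works of Simpson \cite{S1,S2}, who continued Laplace transforms of transport matrices of generic pencils of connections on a compact curve, in any rank. In several variables, the results we know concern exponential integrals, see \cite{KS2}, and particular systems such as the Pearcey system \cite{ASU}. For convergence of the Borel transforms of perturbation series near the origin, see Garay \cite{G}.

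\subsection{Idea of the proof}

We restrict \eqref{system} to an algebraic curve. The resulting ODE is far from generic. Its leading matrix may have Jordan blocks, its coefficients may diverge in $\hbar$, and the points of interest may be singular. We therefore prove a statement in one variable, Theorem~\ref{key}, which allows all of this. The main theorems are deduced from it in Sec.~\ref{deduction}.

The Borel transform of a solution is a sum of integrals over families of paths whose pieces are labelled by eigenvalues. As in \cite{S1,S2}, we continue it by moving the families. As in \cite{Sa}, we control the sum by Jacobian bounds for a Lipschitz deformation. The difficulty is that the deformed paths can become very long when the Borel variable comes close to a singularity, whereas the set of singularities must be fixed in advance.

Sec.~\ref{flow} resolves this by an explicit flow along which the \emph{homology class} of a labelled path grows at a bounded rate, however long the path is. This estimate is an analogue of the support property of \cite{KS1}. The proof of Theorem~\ref{key} is completed in Sec.~\ref{proofkey}.

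\section{Conventions and notation}

\subsection{Resurgent series}\label{borel}

The Borel transform of $f=\sum f_k\hbar^k$ is $\hat f(s)=\sum f_ks^k/k!$. Thus $\hbar fg$ corresponds to the convolution $\hat f*\hat g$, and $f/\hbar$ to $\partial_s\hat f$ when $f_0=0$.

Let $\Omega=(\Omega_L)_{L>0}$ be a family of finite subsets of $\C$. We call $f$ \emph{$\Omega$-resurgent} if $\hat f$ converges and, for every $L$, continues along each Lipschitz path of length $<L$ that starts at $0$ and afterwards avoids $\Omega_L$. We call $f$ \emph{resurgent} if this holds for some $\Omega$. This is the definition of Kamimoto and Sauzin, and we use their theorem.

\begin{Thm}[{\cite[Th.~1.3 and Sec.~5]{KaS}}]\label{subst}
For every $\Omega$ there is a family $\Omega'$, consisting of finite sums of points of the sets $\Omega_L$, with the following property. If $f_1,\dots,f_m$ are $\Omega$-resurgent and $\Phi$ is holomorphic near the vector of their constant terms, then $\Phi(f_1,\dots,f_m)$ is $\Omega'$-resurgent.
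\end{Thm}

In \cite{KaS} the family $\Omega'$ also depends on a lower bound for the radii of convergence. Such a bound is $\min(1,\dist(0,\Omega_1\setminus\{0\}))$.

\subsection{Families}

Let $f(y,\hbar)$ have holomorphic coefficients on a complex manifold $T$, and let $\hat f$ converge in a neighborhood of $T\times\{0\}$.

\begin{Lemma}\label{hartogs}
Suppose that each $\hat f(y,\cdot)$ continues along a fixed path $\beta$, with radius of convergence at least $\delta>0$ at every point of $\beta$. Then the continuation is jointly holomorphic. If $T$ is a disc, it suffices to make the assumption for $y$ different from the center.
\end{Lemma}

\begin{proof}
If the continuation is holomorphic near $T\times\{\beta(t)\}$, then it is holomorphic on $T\times\{|s-\beta(t)|<\delta\}$, by Hartogs' lemma on series in powers of $s-\beta(t)$ (see \cite[Sec.~2.2]{H}). For a disc, apply this to the punctured disc and use the maximum principle for the coefficients of the series. Finitely many such steps cover $\beta$.
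\end{proof}

We call $f$ a \emph{resurgent family} if one $\Omega$ serves for all $y\in T$. By Lemma~\ref{hartogs}, resurgent families can be differentiated in $y$ and integrated over compact cycles in $T$. By Theorem~\ref{subst}, they can be substituted into holomorphic functions. Here we also use the standard fact that substitution preserves locally uniform bounds $|f_k|\le C^{k+1}k!$.

\subsection{Series with entire Borel transform}

Let $\cE(T)$ be the set of series whose Borel transform is holomorphic on $T\times\C$. If $|\hat B_j|\le C$ for $|s|\le\rho$, then for these $s$
\begin{equation}\label{conv}
\big|\big((\hbar B_1)\cdots(\hbar B_e)\big)^{\wedge}(s)\big|\le C^e|s|^e/e!.
\end{equation}
Hence $\cE(T)$ is an algebra, closed under exponentials as well as under derivatives and primitives in $T$. Convolution with an entire function can be computed along any path of continuation. So multiplication by a series with entire Borel transform preserves $\Omega$-resurgence.

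\subsection{The curve and the forms $\lambda_i$}\label{curve}

Let $\Sigma$ be a compact Riemann surface and $F\subset\Sigma$ a finite set of at least three points. Put $\Sigma^\circ=\Sigma\setminus F$. We identify the universal cover of $\Sigma^\circ$ with the unit disc $\DD$, with coordinate $z$, and fix $z_0\in\DD$.

Let $\lambda_1=0,\lambda_2,\dots,\lambda_r$ be meromorphic $1$-forms on $\Sigma$ such that $\lambda_i-\lambda_j$ has neither zeros nor poles on $\Sigma^\circ$ for $i\ne j$. On $\DD$ we identify a $1$-form with its coefficient at $dz$.

\section{A theorem in one variable and deduction of the main results}\label{deduction}

\subsection{Statement of the theorem}

Let $\C^D=\bigoplus_{i=1}^r\C^{D_i}$, where $D_1=1$ and the first summand is spanned by $e_1$. Subscripts of matrices refer to blocks. Consider on $\DD$ the system
\begin{equation}\label{ode}
\hbar\,\partial_z\Psi=(-\Lambda+N+\hbar B)\Psi .
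\end{equation}
Here $\Lambda$ equals $\lambda_i$ on the $i$-th summand. The matrix $N(z)$ is holomorphic, block diagonal and strictly upper triangular. The entries of $B$ belong to $\cE(\DD)$, and $B_{11}=0$.

\begin{Thm}\label{key}
The system \eqref{ode} has a formal solution $\Psi=e_1+O(\hbar)$ with the following properties.

a) $\hat\Psi$ converges near $\DD\times\{0\}$, and $\Psi(z,\hbar)$ is resurgent for every $z\in\DD$.

b) Let $\sq$ be a row vector over $\cE(\DD)$, and let $f\in F$. Suppose that, on a component of the preimage of a punctured neighborhood of $f$, the coefficients of $\sq\Psi$ are pull-backs of functions holomorphic in the full neighborhood. Then the value of $\sq\Psi$ at $f$ is resurgent.

In both cases the sets $\Omega_L$ lie in a finitely generated group and do not depend on $N,B,\sq$. If $B$ and $\sq$ depend holomorphically on a parameter, these series form resurgent families.
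\end{Thm}

Every formal solution of \eqref{ode} on a connected open set is a multiple of $\Psi$ by an element of $\C[[\hbar]]$. Indeed, its lowest nonzero coefficient is annihilated by $-\Lambda+N$, so it is proportional to $e_1$. The factor is constant, by the first component of \eqref{ode} and $B_{11}=0$. Subtract a multiple of $\Psi$ and repeat.

In the rest of this section we assume Theorem~\ref{key}.

\subsection{Reduction to a first order system}

Let $\psi$ be as in Theorem~\ref{main}. Since the generic fiber of $V$ is finite, there is an affine open set $X'\subset X$ such that $\cO(X')[p]/(P^0_l)$ is free over $\cO(X')$. We may assume that it has a basis of $D$ monomials $p^\alpha$, the first of which is $1$. Let $A^0_j$ be the matrix expressing the products $p_jp^\alpha$ in this basis. Let $\Phi$ be the column of the corresponding derivatives $(\hbar\partial)^\alpha\psi$.

\begin{Lemma}\label{firstorder}
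There are matrices $A_j=A^0_j+O(\hbar)$ over $\cE(X')$ such that $\hbar\partial_j\Phi=A_j\Phi$. For any operator $Q$ with coefficients in $\cO(X')[\hbar]$, there is a row $\sr$ over $\cE(X')$ with $Q\psi=\sr\Phi$.
\end{Lemma}

\begin{proof}
Lift the relations defining $A_j^0$ from symbols to operators. This gives
\[
\hbar\partial_j\Phi=A^0_j\Phi+\hbar R_j\psi ,
\]
where the $R_j$ are columns of operators with coefficients in $\cO(X')[\hbar]$. Let $q$ bound their orders.

For unknown matrices $A_j$, define rows $\sr_\alpha$ as follows. Put $\sr_0=(1,0,\dots,0)$. For $\alpha\ne0$, take the least $j$ with $\alpha_j>0$, lower $\alpha_j$ by one to get $\alpha'$, and put $\sr_\alpha=\hbar\partial_j\sr_{\alpha'}+\sr_{\alpha'}A_j$. Replacing each $(\hbar\partial)^\alpha$ in $R_j$ by $\sr_\alpha$ gives a matrix $\mathcal R_j(A)$. The equations
\begin{equation}\label{fixed}
A_j=A^0_j+\hbar\,\mathcal R_j(A)
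\end{equation}
have a unique solution with entries in $\cO(X')[[\hbar]]$.

Put $\Delta_j=\hbar\partial_j\Phi-A_j\Phi$. By induction, $(\hbar\partial)^\alpha\psi-\sr_\alpha\Phi$ is obtained by applying to the $\Delta_j$ operators in $\hbar\partial$ with coefficients in $\cO(X')[[\hbar]]$. Such operators preserve $e^{S/\hbar}\cO[[\hbar]]$. We also have $\Delta_j=\hbar(R_j\psi-\mathcal R_j(A)\Phi)$. So the $\Delta_j$ are divisible by every power of $\hbar$, and they vanish. Consequently $(\hbar\partial)^\alpha\psi=\sr_\alpha\Phi$.

It remains to show that $A_j$ has entries in $\cE(X')$. We use Nagumo norms, as in \cite{CRSS}. Each monomial of $\hbar\mathcal R_j(A)$ contains $e\le q$ derivatives in total, accompanied by the factor $\hbar^{1+e}$. Put $\hbar=h^{q+1}$ and $\varepsilon=h^{q+2}$, so that $\hbar^{1+e}=h^{q+1-e}\varepsilon^e$. Then \eqref{fixed} reads $A=A^0+h\tilde{\mathcal R}$, where $\tilde{\mathcal R}$ is a polynomial in $h$ and the $(\varepsilon\partial)^\alpha A$.

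Treat $h$ and $\varepsilon$ as independent. On a small ball $\mathbb B$ with closure in $X'$, the series $\sum u_e(x)\varepsilon^e$ with finite norm
\[
\sum_e\frac1{e!}\sup_{x\in\mathbb B}\ \dist(x,\partial\mathbb B)^e\,|u_e(x)|
\]
form a Banach algebra. The operators $\varepsilon\partial_j$ are bounded on it, by Cauchy's inequality. The implicit function theorem gives a solution $\sum A_{l,e}h^l\varepsilon^e$ with $|A_{l,e}|\le C^{l+e+1}e!$ on a smaller ball. After we set $\varepsilon=h^{q+2}$, it becomes the formal solution, by uniqueness. Its coefficient at $\hbar^k$ involves only $e\le k(q+1)/(q+2)$. So this coefficient is at most $C^{k+1}k!^{(q+1)/(q+2)}$, and the Borel transform is entire.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Shrink $X'$ so that $Q$ is regular on it. Join $x'$ to $x''$ by a path in $U$. Approximate its image in $\C^n$ by a polynomial path $x(t)$, $0\le t\le1$, with the same endpoints. The new path lifts to $U$, and the lift extends holomorphically to a connected neighborhood $\mathcal N\subset\C$ of $[0,1]$.

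The eigenvalues of $\sum v_jA_j^0(x)$ are the numbers $v\cdot p$, where $p$ runs over the fiber of $V$ with its multiplicities. At a generic point of the graph of $dS$, the $dP_l^0$ span the conormal space of this graph. So $p=dS$ has multiplicity one there. Adding a small term $t(1-t)(v'+tv'')$ to $x(t)$, we make the position and the velocity at $t=1/2$ generic. Then $dS/dt$ is a simple eigenvalue of $\sum\dot x_jA^0_j$ for generic $t$.

Functions on $X$ restrict to algebraic functions of $t$. Let $\Sigma$ be the Riemann surface of the field generated by $t$, these functions, and the eigenvalues of $\sum\dot x_jA^0_j$. Our lift determines a component $\mathcal N'\subset\Sigma$ of the preimage of $\mathcal N$. The pull-back of $\psi$ is defined on $\mathcal N'$. Choose points $f',f''\in\mathcal N'$ above $t=0$ and $t=1$.

Put $A=\sum A_jdx_j=A^0+O(\hbar)$, and let $G\in GL_D(\C(\Sigma))$ bring $A^0$ to Jordan form. Write the distinct eigenforms of $A^0$ as $dS-\lambda_i$, with $\lambda_1=0$. Choose $F\ni f',f''$ so large that Sec.~\ref{curve} applies, $\Sigma^\circ$ maps to $X'$, and $G^{\pm1}$ are regular on $\Sigma^\circ$. Take $z_0$ above $\mathcal N'$, and put
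\[
b=\big(\hbar^{-1}G^{-1}(A-A^0)G-G^{-1}dG\big)_{11},\qquad
\Phi=e^{S/\hbar}\,e^{\int_{z_0}^zb}\;G\,\tilde\Psi .
\]
Then $\tilde\Psi$ solves a system \eqref{ode} on the component of $z_0$ in the preimage of $\mathcal N'\setminus F$. Hence $\tilde\Psi=c(\hbar)\Psi$, and $c(0)\ne0$ because $a_0(x')\ne0$. By Lemma~\ref{firstorder},
\[
e^{-S/\hbar}Q\psi=c\,\sq\Psi,\qquad a=c\,\sq_1\Psi
\]
for some rows $\sq,\sq_1$ over $\cE(\DD)$. So the coefficients of $\sq\Psi$ and $\sq_1\Psi$ are holomorphic on $\mathcal N'$. By Theorem~\ref{key}b, the series $\sq\Psi(f'')$ and $\sq_1\Psi(f')$ are resurgent. The second has a nonzero constant term, so Theorem~\ref{subst} applies to their ratio. \qed

\begin{Remark}\label{param}
Suppose that the $P_l$ depend polynomially on a parameter $E$, while $P_l^0$ and $S$ do not. Suppose that $a$ is holomorphic in $E$ and that $a_0(x')$ never vanishes. Then $\Sigma$, $F$ and the $\lambda_i$ do not depend on $E$, and the estimates of Lemma~\ref{firstorder} are locally uniform in $E$. So $a(x'')/a(x')$ is a resurgent family.
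\end{Remark}

\subsection{Proof of Theorem \ref{pairing}}

We construct a solution of a new system whose value at one point is $1$ and at another point is the pairing.

Translate the coordinates so that $x(x^*)=0$. Multiplying $\psi_0,\psi_1$ by exponentials of affine functions of $x$, we may assume that $S_j$ and $dS_j$ vanish at $x^*$. Denote by $x,x'$ the coordinates on $X\times X$. Choose a closed embedding $y:X\times X\to\C^M$ whose first $2n$ components are $x,x'$. For $u\in\C^M$ and $t\in\C$ put
\[
\phi=u\cdot y-\frac{(x-x')^2}{2t(1-t)}-\frac{(1-t)x^2}{2t},
\]
where $x^2=\sum x_j^2$. For $\chi=e^{(S_0(x)+S_1(x'))/\hbar}(\chi_0+\hbar\chi_1+\cdots)$, define by formal stationary phase near $(x^*,x^*)$
\[
J_\chi(u,t)=(2\pi\hbar)^{-n}\,t^{-n}(1-t)^{-n/2}\int e^{\phi/\hbar}\chi\,dx\,dx' .
\]

\subsubsection{Behavior at $t=0$ and $t=1$}
Put $\Theta=S_0(x)+S_1(x')+u\cdot y$, and use the variables $x$ and $w=x-x'$. The critical point is given by
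\[
(1-t)x=t\,\partial_x\Theta,\qquad w=t(1-t)\,\partial_w\Theta .
\]
For $u=0$ the origin solves these equations. Their Jacobian is a polynomial in $t$. It is nonzero at $t=0$, and also at $t=1$ because $S_0+S_1$ is nondegenerate. Choose a simple arc from $0$ to $1$ that avoids its zeros, and let $U$ be a thin neighborhood of $\{u=0\}\times(\text{this arc})$.

On $U$ the critical point is holomorphic, with $x=O(t)$ and $w=O(t(1-t))$. The critical value and the inverse Hessian are therefore holomorphic too. The product of $t^{2n}(1-t)^n$ and the Hessian determinant is holomorphic and nonzero. Derivatives of the phase of order $\ge3$ have no poles in $t$. By the stationary phase formula, $J_\chi$ has the form \eqref{wkb} on all of $U$.

At $t=0$ the inverse Hessian vanishes. At $t=1$ only its block in the variables $x$ survives, and for $u=0$ this block is the inverse Hessian of $S_0+S_1$. So for $\chi=\psi_0(x)\psi_1(x')$ and $\chi'=\psi_0(x)(Q\psi_1)(x')$ we get
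\begin{equation}\label{ends}
J_\chi(0,0)=\pm1,\qquad J_{\chi'}(0,1)=\pm\langle\psi_0,Q\psi_1\rangle .
\end{equation}

\subsubsection{The system satisfied by $J_\chi$}
The operator $\hbar\partial_u$ acts under the integral as multiplication by $y$. Let $P$ be an operator on $X\times X$. Integration by parts gives
\[
J_{P\chi}=\tilde P(u,t,\hbar\partial_u,\hbar)\,J_\chi ,
\]
where $\tilde P(u,t,y,\hbar)$ is a polynomial in $u,y,\hbar,t^{\pm1},(1-t)^{-1}$, equal to $P^0(y,-d_y\phi)$ at $\hbar=0$. In particular, $J_{\chi'}$ is obtained from $J_\chi$ by an operator with rational coefficients.

Moreover, $J_\chi$ is annihilated by three kinds of operators:
\begin{itemize}
\item the equations of $X\times X$ in $\C^M$, evaluated at $y=\hbar\partial_u$;
\item the operators $\tilde P$, for $P$ in either of the two given systems;
\item the operator $\hbar\partial_t-(\partial_t\phi)|_{y=\hbar\partial_u}+\hbar\,\partial_t\log\big(t^n(1-t)^{n/2}\big)$.
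\end{itemize}
Clear the denominators in $t$. Let $V_0,V_1$ be the schemes defined by the symbols of the given systems. Over $t\ne0,1$, the new symbols define a scheme isomorphic to the preimage of $V_0\times V_1$ under
\[
(y,u,t)\longmapsto(y,-d_y\phi)\in T^*(X\times X).
\]
This map is a submersion, because $y$ is an embedding. So the preimage has dimension at most $M+1$, and the new system is generically holonomic.

The preimage is smooth wherever $V_0\times V_1$ is. As $u$ varies, the critical point fills an open subset of $X\times X$. It therefore reaches points where $V_0\times V_1$ is smooth along the graph of $dS_0\oplus dS_1$. So $J_\chi$ is simple, and Theorem~\ref{main} applies to \eqref{ends}. \qed

\subsection{Proof of Theorem \ref{integrable}}\label{proofint}

\subsubsection{The normal form}
After taking linear combinations of the $H_j$, the quadratic parts of their symbols are $\xi_j\eta_j$ in suitable linear symplectic coordinates at $m^*$. Exchanging $(\xi_j,\eta_j)$ with $(\eta_j,-\xi_j)$ for some $j$, we make the plane $\eta=0$ transversal to the cotangent fiber. Fix such a choice. For a potential well, take the plane corresponding to the decaying Gaussian.

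The unstable manifold of $\sum H_j^0$ is then the graph of $dS$ for a holomorphic function $S$, and all $H^0_j$ vanish on it. Hence
\[
\hbar^{-1}e^{-S/\hbar}H_je^{S/\hbar}=v_j+b_j+O(\hbar),
\]
where the $v_j$ are vector fields, the $b_j$ are functions, and the operators $v_j+b_j$ commute.

The linear part of $v=\sum v_j$ is the identity. By Poincar\'e's theorem, $v=\sum y_j\partial_{y_j}$ in suitable coordinates on a polydisc. The $v_j$ commute with $v$, so they are linear: $v_j=\theta_j:=y_j\partial_{y_j}$. Conjugation by a nonvanishing function makes $\sum b_j$ constant. Then $vb_j=0$, so each $b_j$ is a constant $c_j$.

Suppose inductively that the $j$-th operator is a polynomial in $\theta$ and $\hbar$ up to $\hbar^kR_j+O(\hbar^{k+1})$. Decompose $R_j=\sum_{\alpha\in\Z^n}R_{j,\alpha}$, where $[\theta_l,R_{j,\alpha}]=\alpha_lR_{j,\alpha}$. Commutativity gives $\alpha_lR_{j,\alpha}=\alpha_jR_{l,\alpha}$. Put $T_k=-\sum_{\alpha\ne0}R_{j,\alpha}/\alpha_j$, using for each $\alpha$ any $j$ with $\alpha_j\ne0$. This series converges on the same polydisc. Conjugation by $1+\hbar^kT_k$ replaces $R_j$ by $R_{j,0}$, which is a polynomial in $\theta$.

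We obtain a formal differential operator $T$, whose leading term is a nonvanishing function, such that
\[
T^{-1}e^{-S/\hbar}H_je^{S/\hbar}T=\hbar\,\sF_j(\theta,\hbar),\qquad \sF_j(\nu,\hbar)=\nu_j+c_j+O(\hbar).
\]
The vector $\sF$ is the \emph{quantum Birkhoff normal form}.

For $\nu\in\Z_{\ge0}^n$, the joint eigenfunction $e^{S/\hbar}Ty^\nu$ is regular at the center. Rescale the distance to the center by $\sqrt\hbar$ and drop the affine part of $S$. The eigenfunction becomes a Gaussian times a series in $\sqrt\hbar$ with polynomial coefficients. On Gaussians times polynomials, the quadratic parts of the $H_j$ have simple joint spectrum. So $\hbar\sF(\nu,\hbar)$ is the unique perturbation series that starts with $\hbar(\nu+c)$, namely the \emph{Rayleigh--Schr\"odinger series}.

\subsubsection{The inverse series is a monodromy}
For $E\in\C^n$, let $\nu(E,\hbar)=E-c+O(\hbar)$ solve $\sF(\nu,\hbar)=E$. Then $\psi_E=e^{S/\hbar}Ty^{\nu(E,\hbar)}$ is a WKB solution of
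\[
(H_j-\hbar E_j)\psi=0,\qquad j=1,\dots,n,
\]
on the universal cover of $\{y_1\cdots y_n\ne0\}$. This system is generically holonomic, and its symbols do not depend on $E$. The solution is simple, since the Hamiltonian fields $\theta_j$ are independent there.

A loop around $y_j=0$ multiplies $\psi_E$ by $e^{2\pi i\nu_j(E,\hbar)}$. By Remark~\ref{param}, this factor is a resurgent family. Taking the logarithm, we find that $\nu(E,\hbar)$ is a resurgent family. Finally, for $\nu^*\in\C^n$,
\[
\sF_l(\nu^*,\hbar)=\frac1{(2\pi i)^n}\int_{|E_j-c_j-\nu^*_j|=1}
\frac{E_l\,\det(\partial\nu/\partial E)}{\prod_j(\nu_j(E,\hbar)-\nu_j^*)}\,dE .
\]
This identity is checked modulo each power of $\hbar$, by truncating $\nu$ and applying the residue formula for small $\hbar$. The integrand is a resurgent family near the torus, so the integral is resurgent. \qed

\section{A flow on labelled paths}\label{flow}

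We keep the notation of Sec.~\ref{curve}. Until Proposition~\ref{flowprop}, the constants $c,C>0$ depend only on $\Sigma,F,\lambda_i$ and on the choices made below.

\subsection{Geometry near $F$}

Choose disjoint closed coordinate discs $U_f$, $f\in F$, with coordinates $y$ centered at $f$. Choose a smooth nowhere vanishing $(1,0)$-form $\vartheta$ on $\Sigma^\circ$ that equals $(y/|y|)^{m_f}dy/y$ on each $U_f$. Such a form exists for suitable integers $m_f$. The metric $|\vartheta|$ is complete, and we measure differential forms in this metric.

Write $\lambda_i=\mu_i\vartheta$. For any collection of functions $e_i$, put $e_{ij}=e_i-e_j$. Write $i\sim_fj$ if $\lambda_i-\lambda_j$ is holomorphic at $f$; this is an equivalence relation. Near $f$, the form $\lambda_i-\lambda_j$ is a power of $y$ times a unit. This gives, for $i\ne j$,
\begin{align}
&|d\vartheta|\le C,\qquad |d\mu_{ij}|\le C|\mu_{ij}| &&\text{on }\Sigma^\circ;\label{loglip}\\
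&|\mu_{ij}|\ge c &&\text{outside the discs $U_f$ with $i\sim_fj$};\label{gap}\\
&\Big|\int_f^{\,\cdot}(\lambda_i-\lambda_j)\Big|\le C|\mu_{ij}| &&\text{on $U_f$, if $i\sim_fj$}.\label{prim}
\end{align}

\subsection{Labelled paths and their periods}\label{labelled}

A \emph{labelled path} is a pair $(\gamma,\iota)$. Here $\gamma:[0,1]\to\DD$ is a Lipschitz path from $z_0$ to $z$, and $\iota:[0,1]\to\{1,\dots,r\}$ is a step function. Let $\iota=i_m$ on $(\tau_m,\tau_{m+1})$, where $0=\tau_0\le\dots\le\tau_{k+1}=1$. The points $z_m=\gamma(\tau_m)$ are the \emph{vertices}. The \emph{action}
\begin{equation}\label{action}
W=\int_0^1\lambda_\iota(\dot\gamma)\,d\tau=\sum_{m=0}^k\int_{z_m}^{z_{m+1}}\lambda_{i_m}
\end{equation}
is a holomorphic function of the vertices. We use the same terms for paths in $\Sigma^\circ$.

Take $r$ copies of $\Sigma^\circ$, and glue the $i$-th copy to the $j$-th over $U_f\setminus\{f\}$ whenever $i\sim_fj$. The resulting space $Y$ has the homotopy type of a finite complex. Represent a basis of $H^1(Y,\Z)$ by maps $g^1,\dots,g^b:Y\to S^1$. We choose them smooth on each copy, and equal there to a power of $y/|y|$ over each $U_f$. Let $\eta_i$ be the closed $\R^b$-valued form $(d\arg g^1,\dots,d\arg g^b)$ on the $i$-th copy, and put
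\[
\bn(\gamma,\iota)=\int_0^1\eta_\iota(\dot\gamma)\,d\tau\in\R^b .
\]
Write a component of $\eta_i$ as $\operatorname{Re}(e_i\vartheta)$. The $e_i$ and $de_i$ are bounded, and $e_{ij}=0$ on $U_f$ if $i\sim_fj$. So \eqref{gap} gives
\begin{equation}\label{adm}
|e_{ij}|+|de_{ij}|\le C|\mu_{ij}| .
\end{equation}
By \eqref{loglip}, the same inequality holds for $e=\mu$.

Call a labelled path \emph{reduced} if every change of label, from $i$ to $j$, takes place in a disc $U_f$ with $i\sim_fj$. Such a path is a path in $Y$. Its \emph{period} is the action obtained by moving each change of label to the center of its disc:
\[
Z=W-\sum_{m:\ i_{m-1}\ne i_m}\int_f^{z_m}(\lambda_{i_{m-1}}-\lambda_{i_m}).
\]
Let $\Omega(R,z)$ be the set of periods of reduced paths in $\Sigma^\circ$ with $|\bn|\le R$ that join the images of $z_0$ and $z$.

\begin{Lemma}\label{finite}
The set $\Omega(R,z)$ is finite. For fixed $z$, all these sets lie in one finitely generated group.
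\end{Lemma}

\begin{proof}
For each $f$, choose a representative in every class of $\sim_f$, and denote by $i_f$ the representative of $i$. Let $\phi_i$ be a smooth function on $\Sigma$ equal to $\int_f(\lambda_i-\lambda_{i_f})$ on each $U_f$. The closed forms $\lambda_i-d\phi_i$ agree on the glued parts, so they define a class in $H^1(Y,\C)$. The period of a reduced path is the integral of these forms plus $\phi_{i_k}(z)-\phi_{i_0}(z_0)$.

Two reduced paths with the same first and last labels differ by a loop in $Y$. The difference of their vectors $\bn$ lies in $2\pi\Z^b$. It determines the homology class of the loop modulo torsion, and hence, additively, the difference of the periods.
\end{proof}

\subsection{The distance to reduced paths}

Parametrize a labelled path by $\sigma\in[0,\ell]$, where $\dot\sigma=1+|\vartheta(\dot\gamma)|$. Thus $\ell\ge1$, and $\gamma$ has speed at most $1$ with respect to $\sigma$. Put $\kappa(u)=\max(1-|u|,0)$. For $e$ as in \eqref{adm}, define
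\begin{equation}\label{defM}
M_e(\tau)=e_{\iota(\tau)}(\gamma(\tau))-\int_0^\tau de_\iota(\dot\gamma)\,d\tau' .
\end{equation}
This is a step function with jumps $e_{i_mi_{m-1}}(z_m)$. For $p=1,2$ put
\[
[M_e]_p^p=\iint\kappa(\sigma-\sigma')\,|M_e(\sigma)-M_e(\sigma')|^p\,d\sigma\,d\sigma' ,\qquad M=M_\mu .
\]
Put also $\Delta(\sigma,\sigma')=|\mu_{\iota(\sigma')\iota(\sigma)}(\gamma(\sigma'))|$ and $[\Delta]_p^p=\iint\kappa(\sigma-\sigma')\Delta^p\,d\sigma\,d\sigma'$.

\begin{Lemma}\label{compare}
We have $[M_e]_p\le C[\Delta]_p$ and $[\Delta]_p\le C[M]_p$. The constants do not depend on $\ell$ or on the number of vertices.
\end{Lemma}

\begin{proof}
Fix $\sigma$ and put $i=\iota(\sigma)$. Subtracting $e_i$ from all the $e_j$ does not change the jumps, so
\[
M_e(\sigma')-M_e(\sigma)=e_{\iota(\sigma')i}(\gamma(\sigma'))-\int_\sigma^{\sigma'}de_{\iota(\sigma'')i}\Big(\frac{d\gamma}{d\sigma''}\Big)\,d\sigma'' .
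\]
Let $I$ be the operator that integrates over the interval between $\sigma$ and $\sigma'$. By \eqref{adm}, the left side is at most $C(\Delta+I\Delta)$ in modulus. For $e=\mu$ we also get $\Delta\le|M-M(\sigma)|+CI\Delta$. By Gronwall's inequality,
\[
\Delta\le|M-M(\sigma)|+C\,I|M-M(\sigma)|\qquad\text{for }|\sigma'-\sigma|\le1 .
\]
Since $\kappa(u)$ decreases with $|u|$, the operator $I$ has norm at most $1$ on $L^p(\kappa(\sigma-\sigma')d\sigma')$. Take norms and integrate over $\sigma$.
\end{proof}

\begin{Lemma}\label{loja}
If $|\bn|\le R-1$, then $[M]_1\ge c\min\big(1,\dist(W,\Omega(R,z))\big)$.
\end{Lemma}

\begin{proof}
Divide $[0,\ell]$ into equal intervals $I_l$ of length between $1/8$ and $1/4$. Averaging over all choices of points $\sigma_l\in I_l$, we find a choice for which
\[
\sum_l\int_{I_l}\Delta(\sigma_l,\sigma')\,d\sigma'+\sum_l\Delta(\sigma_l,\sigma_{l+1})\le C[\Delta]_1\le C[M]_1 .
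\]
Replace $\iota$ by the constant $\iota(\sigma_l)$ on $I_l$. By the bound on the first sum and \eqref{adm}, this changes $W$ and $\bn$ by at most $C[M]_1$. By the bound on the second sum and \eqref{loglip}, the new path satisfies
\[
\sum_m|\mu_{i_mi_{m-1}}(z_m)|\le C[M]_1 .
\]
If $[M]_1$ is smaller than a fixed constant, the new path has $|\bn|\le R$, and it is reduced by \eqref{gap}. By \eqref{prim}, its action is within $C[M]_1$ of its period.
\end{proof}

\subsection{The vector field}

Define a function $v$ along the path by $v(0)=0$ and
\begin{equation}\label{defv}
\frac{dv}{d\sigma}=\int_0^\ell\kappa(\sigma-\sigma')\,\overline{\big(M(\sigma)-M(\sigma')\big)}\,d\sigma' .
\end{equation}
By antisymmetry, $v(\sigma)$ is the integral of $\kappa(\sigma_1-\sigma_2)\overline{(M(\sigma_1)-M(\sigma_2))}$ over $\sigma_1<\sigma<\sigma_2$. Hence
\begin{equation}\label{vbounds}
v(\ell)=0,\qquad \int|dv|\le[M]_1,\qquad \int|v|\,d\sigma\le[M]_1 .
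\end{equation}
When $[M]_2\ne0$, let $\xi(\gamma,\iota)$ be the vector field along $\gamma$ given by $\vartheta(\xi)=2v/[M]_2^2$. We move $\gamma$ along $\xi$ and keep $\iota$ fixed.

Since $v$ vanishes at both ends, symmetrization gives
\[
-\int v\,dM_e=\int M_e\,dv=\frac12\iint\kappa\,\overline{(M(\sigma)-M(\sigma'))}\,\big(M_e(\sigma)-M_e(\sigma')\big)\,d\sigma\,d\sigma' .
\]
For $e=\mu$, the left side is the variation of \eqref{action} under $\vartheta(\delta\gamma)=v$. For the other $e$, its real part is the variation of a component of $\bn$. Lemma~\ref{compare} and the Cauchy--Schwarz inequality now give the main estimate:
\begin{equation}\label{support}
dW(\xi)=1,\qquad |d\bn(\zeta\xi)|\le C_1|\zeta|\quad(\zeta\in\C).
\end{equation}
The constant $C_1$ does not depend on the labelled path.

\subsection{Existence of the flow}

Put $\|\gamma-\gamma'\|=\int|\dot\gamma-\dot\gamma'|\,d\tau$, and let $|\iota-\iota'|$ be the measure of the set $\{\iota\ne\iota'\}$. Call a collection of paths $\gamma^\iota$, indexed by labellings, \emph{regular} if the paths lie in a compact set $K\subset\DD$ and
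\[
\sup|\dot\gamma^\iota|\le C_0,\qquad \|\gamma^\iota-\gamma^{\iota'}\|\le C_0|\iota-\iota'| .
\]
We refer to $K$ and $C_0$ as its \emph{bounds}.

\begin{Prop}\label{flowprop}
Let $\beta(t)$ be a path in $\C$ of length at most $L$, at distance at least $\delta\in(0,1]$ from $\Omega(R_0+C_1L+1,z)$. Take a regular collection with $W=\beta(0)$ and $|\bn|\le R_0$. Then the solutions of
\[
\partial_t\gamma=\beta'(t)\,\xi(\gamma,\iota)
\]
exist along all of $\beta$ and satisfy $W=\beta(t)$. They form regular collections whose bounds depend only on $L$, $\delta$ and the initial bounds. In the norm $\|\cdot\|$, they are Lipschitz functions of the initial path, of $\iota$, and of $\beta'\in L^1$.
\end{Prop}

\begin{proof}
We may assume $|\beta'|=1$. For fixed $\iota$, the field $\xi$ is locally Lipschitz on the open subset $[M]_2\ne0$ of the Banach space of Lipschitz paths. So it suffices to give a priori bounds. By \eqref{support}, $W=\beta(t)$ and $|\bn|\le R_0+C_1L$. Lemma~\ref{loja} then gives $[M]_1\ge c\delta$.

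We have $\partial_t\vartheta(\dot\gamma)=\partial_\tau\vartheta(\partial_t\gamma)+d\vartheta(\partial_t\gamma,\dot\gamma)$. Hence
\begin{equation}\label{speed}
|\partial_t\dot\sigma|\le C\big(|\dot v|+|v|\dot\sigma\big)/[M]_2^2 .
\end{equation}
Integrate over $\tau$, and use \eqref{vbounds} and $[M]_1^2\le\ell\,[M]_2^2$:
\[
\partial_t\ell\le C[M]_1/[M]_2^2\le C\ell/[M]_1\le C\ell/\delta .
\]
So $\ell$ stays bounded. By completeness of the metric, the paths stay in a compact subset of $\DD$. It follows that $M$ is bounded, by \eqref{defM}, and that $[M]_2$ is bounded below. By \eqref{defv}, $|v|\le C$ and $|\dot v|\le C\dot\sigma$. Now \eqref{speed} gives $|\partial_t\dot\sigma|\le C\dot\sigma$, so $\sup|\dot\gamma|$ is bounded. None of these bounds depends on $\iota$. This proves existence.

Take two labelled paths satisfying these bounds, and put $\epsilon=\|\gamma-\gamma'\|+|\iota-\iota'|$. The two functions $\dot\sigma$ differ by $O(\epsilon)$ in $L^1(d\tau)$, so the functions $\sigma$ differ by $O(\epsilon)$ uniformly. By \eqref{defM}, the functions $M$ differ by $O(\epsilon)$ in $L^1$. Since $\kappa$ is Lipschitz, the same holds for $\dot v$, and the numbers $[M]_2^2$ differ by $O(\epsilon)$. Thus $\|\xi(\gamma,\iota)-\xi(\gamma',\iota')\|\le C\epsilon$. Gronwall's inequality proves the remaining statements.
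\end{proof}

\section{Proof of Theorem \ref{key}}\label{proofkey}

We may assume $r\ge2$. In this section, constants may depend on $z$, on $L$ and $\delta$, and on the system. They never depend on the word $\bi$ or on its length.

\subsection{Words and initial chains}

A \emph{word} is a sequence $\bi=(i_0,\dots,i_k)$ of labels, with $i_0=1$, in which no two consecutive letters equal $1$. Let $k\ge1$. Denote by $\Pi_\bi$ the polytope of points $0\le\tau_1\le\dots\le\tau_k\le1$ for which the corresponding labelling equals $1$ on a set of measure $1/2$.

This linear constraint contains $\tau_1$ with coefficient $1$, and the other $\tau_m$ with coefficients $0,\pm1$. So $\tau_2,\dots,\tau_k$ are coordinates on $\Pi_\bi$, and its volume is at most $1/(k-1)!$. Changing one coordinate by $\epsilon$ changes at most one other $\tau_m$, by the same amount.

For such a labelling $\iota$, put
\[
\alpha(\tau)=2\big|[0,\tau]\cap\{\iota=1\}\big|,\qquad \gamma^0=z_0+\alpha\,(z-z_0),\qquad
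\chi(\tau)=\int_{[0,\tau]\cap\{\iota\ne1\}}\frac{2\,d\tau'}{\lambda_\iota(\gamma^0)} .
\]
For small $\zeta\in\C$, the path
\begin{equation}\label{initial}
\gamma=\gamma^0+\zeta\,\big(\chi-\alpha\,\chi(1)\big)
\end{equation}
joins $z_0$ to $z$. Since $\lambda_1=0$, its action is $\zeta+O(\zeta^2)$, uniformly in $\iota$. So for $|s|<s_0$ we can solve $W=s$ for $\zeta$, holomorphically in $(z,s)$. The radius $s_0$ is independent of $\iota$ and locally uniform in $z$.

All ingredients of \eqref{initial} are Lipschitz in $\iota$, so the resulting paths form regular collections with uniform bounds. After decreasing $s_0$, they satisfy
\[
|\bn|\le R_0(z):=\Big|\int_{z_0}^z\eta_1\Big|+1 .
\]
Their vertices $\bz=(z_1,\dots,z_k)$ define a chain $\Gamma_s:\Pi_\bi\to\{W=s\}\subset\DD^k$. Every facet of $\Pi_\bi$ is mapped into one of the hypersurfaces $z_m=z_{m+1}$, $0\le m\le k$, where $z_{k+1}=z$. We call these hypersurfaces \emph{diagonals}. The flow of Proposition~\ref{flowprop} preserves this property of a chain, because it does not change the $\tau_m$.

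\subsection{The integrals and their estimates}

Put
\[
c_\bi(\bz,\hbar)=(N+\hbar B)_{i_ki_{k-1}}(z_k)\cdots(N+\hbar B)_{i_1i_0}(z_1)\,e_1 .
\]
Let $k'\ge k/2$ be the number of letters different from $1$. Expand the product. A factor $N$ can only join two equal letters different from $1$, and $D$ consecutive factors $N$ give zero. So every nonzero term contains $e$ factors $\hbar B$, where
\begin{equation}\label{count}
e\ge k-k'+k'/D\ge k/D .
\end{equation}
By \eqref{conv}, $|\hat c_\bi(\bz,s)|\le C^k/\lfloor k/D\rfloor!$ when the $z_m$ and $s$ lie in fixed compact sets.

Since $\partial W/\partial z_1=-\lambda_{i_1}(z_1)\ne0$, the form $d\bz/dW=-dz_2\cdots dz_k/\lambda_{i_1}(z_1)$ is holomorphic on $\DD^k$. For a chain $\Gamma:\Pi_\bi\to\{W=s\}$, put
\[
\theta_\bi(\Gamma;s')=\int_\Gamma\hat c_\bi(\bz,s')\,\frac{d\bz}{dW}.
\]
This function is entire in $s'$.

\begin{Lemma}\label{estimate}
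If $\Gamma$ comes from a regular collection, then for bounded $s'$
\[
|\theta_\bi(\Gamma;s')|\le\frac{C^k}{(k-1)!\,\lfloor k/D\rfloor!},
\]
where $C$ depends on the collection only through its bounds.
\end{Lemma}

\begin{proof}
Compare two points $\tau,\tau'$ of $\Pi_\bi$, with paths $\gamma,\gamma'$. Put
\[
\delta z_m=\gamma(\tau_m)-\gamma'(\tau_m')=(\gamma-\gamma')(\tau_m)+\big(\gamma'(\tau_m)-\gamma'(\tau'_m)\big).
\]
Then
\[
\sum_m|\delta z_{m+1}-\delta z_m|\le\|\gamma-\gamma'\|+2C_0\sum_m|\tau_m-\tau'_m|\le3C_0\sum_m|\tau_m-\tau_m'| .
\]
So each column of the Jacobian matrix of $(z_2,z_3-z_2,\dots,z_k-z_{k-1})$ with respect to $(\tau_2,\dots,\tau_k)$ has $\ell^1$-norm at most $6C_0$. By Hadamard's inequality, the determinant is at most $(6C_0)^{k-1}$. It equals the Jacobian of $(z_2,\dots,z_k)$. Combine this with the bounds for $\hat c_\bi$ and for the volume of $\Pi_\bi$.
\end{proof}

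\begin{Lemma}\label{holo}
Let $\Gamma_{b,s}:\Pi_\bi\to\{W=s\}$ be chains, where $b$ ranges over a convex subset of a real vector space and $s$ over a disc. Suppose that they are jointly Lipschitz in all variables and map facets to diagonals. Then $\theta_\bi(\Gamma_{b,s};s')$ is independent of $b$ and holomorphic in $s$.
\end{Lemma}

\begin{proof}
The integral $\theta_\bi$ is continuous in $(b,s)$, since Lipschitz chains that converge uniformly, with bounded Lipschitz constants, converge as currents. For a segment $I$ in the parameter space, $\int_I\theta_\bi\,ds$ is the integral of $\hat c_\bi\,d\bz$ over the image of $I\times\Pi_\bi$. This holomorphic $k$-form is closed and vanishes on the diagonals. By Stokes' formula, $\theta_\bi\,ds$ has zero integral around every triangle. It therefore has a $C^1$ primitive, which is independent of $b$ and satisfies the Cauchy--Riemann equation in $s$.
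\end{proof}

\subsection{The formal solution}

For $|s|<s_0$, put
\begin{equation}\label{defg}
g_\bi(z,s)=\int_0^s\theta_\bi(\Gamma_{s''};s-s'')\,ds''=\int_{\Xi_\bi(z,s)}\hat c_\bi(\bz,s-W)\,d\bz .
\end{equation}
Here $\Xi_\bi(z,s)$ is the chain swept out by $\Gamma_{\epsilon s}$, $0\le\epsilon\le1$. For the one-letter word put $g_{(1)}=e_1$. The functions $g_\bi$ are holomorphic in $(z,s)$. Let $G_\bi(z,\hbar)$ be the series whose Borel transform is $g_\bi$.

On $\Xi_\bi$, the $k'$ differences $z_{m+1}-z_m$ with $i_m\ne1$ are $O(s)$, together with their derivatives along the chain. By \eqref{count}, $g_\bi$ vanishes at $s=0$ to order at least $k+k'/D\ge k+k/(2D)$. So the sum
\[
\Psi=\sum_\bi\hbar^{-k}G_\bi=e_1+O(\hbar)
\]
converges $\hbar$-adically.

\begin{Lemma}
For suitable orientations of the polytopes $\Pi_\bi$, the series $\Psi$ solves \eqref{ode}.
\end{Lemma}

\begin{proof}
Let $k\ge1$, and let $\bi'$ be $\bi$ without its last letter. Apply $\partial_z+\lambda_{i_k}(z)\partial_s$ to the last integral in \eqref{defg}. This operator annihilates $s-W$, so only the motion of the boundary contributes.

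The boundary lies in the hypersurface $W=s$ and in the diagonals. All these hypersurfaces stay fixed, except for $z_k=z$, which moves with unit speed. The faces lying in fixed hypersurfaces contribute zero, because the integrand is a holomorphic $k$-form.

For $k\ge2$, the face $\epsilon=0$ lies in the fixed diagonal $z_1=z_2$. The only moving face is $\tau_k=1$, and it is the chain $\Xi_{\bi'}(z,s)$. For $k=1$, the moving face is $\epsilon=0$, which is the point $z_1=z$. Orient $\Pi_\bi$, by induction on $k$, so that the moving face contributes with a plus sign.

Convolution with $\hat B(z,\cdot)$ commutes with the first integral in \eqref{defg}. We conclude that
\[
(\partial_z+\hbar^{-1}\lambda_{i_k})\,G_\bi=(N+\hbar B)_{i_ki_{k-1}}\,G_{\bi'} .
\]
Multiply by $\hbar^{1-k}$ and sum over all words. Sequences with two consecutive letters $1$ are not needed, since $(N+\hbar B)_{11}=0$.
\end{proof}

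\subsection{Proof of part a)}

We have $\hat\Psi=\sum_\bi\partial_s^kg_\bi$. There are at most $r^k$ words with $k+1$ letters. On discs of a fixed radius $\delta$, Lemma~\ref{estimate} and Cauchy's inequality give the majorant
\begin{equation}\label{majorant}
\sum_{k\ge1}r^k\,\frac{k!}{\delta^k}\cdot\frac{C^k}{(k-1)!\,\lfloor k/D\rfloor!}<\infty .
\end{equation}
So $\hat\Psi$ converges for $|s|<s_0$, locally uniformly in $z$.

Fix $L$, and put
\[
R=R_0(z)+C_1(L+1)+1,\qquad \Omega_L=\Omega(R,z).
\]
This set is finite by Lemma~\ref{finite}, and it contains $0$. Consider a path of length $<L$ that starts at $0$ and afterwards avoids $\Omega_L$. Discard a short initial piece lying in $\{|s|<s_0\}$. What remains is a path $\beta$, starting at a point $s_*$ of this disc, whose distance from $\Omega_L$ is at least $3\delta$ for some small $\delta>0$.

Take $s$ with $|s-\beta(t)|<2\delta$. Transport $\Gamma_{s_*}$ by Proposition~\ref{flowprop}, first along $\beta$ up to time $t$, then along the segment from $\beta(t)$ to $s$. We obtain chains $\Gamma_{t,s}$ in $\{W=s\}$. They come from regular collections with common bounds and are Lipschitz in all variables.

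By Lemma~\ref{holo}, $\theta_\bi(\Gamma_{t,s};s')$ is holomorphic in $s$ and locally independent of $t$. For $t=0$ and $s$ near $s_*$, it equals $\theta_\bi(\Gamma_s;s')$. To see this, apply Lemma~\ref{holo} to the chains obtained by transporting $\Gamma_b$ along the segment from $b$ to $s$, and compare $b=s_*$ with $b=s$.

Thus $\theta_\bi(\Gamma_s;s')$ continues along $\beta$, and the continuation satisfies the bound of Lemma~\ref{estimate}. It is entire in $s'$. So the first integral in \eqref{defg}, taken along the path of continuation, continues $g_\bi$ to the discs $|s-\beta(t)|<2\delta$ with the same kind of bound. The majorant \eqref{majorant} now applies on the discs $|s-\beta(t)|<\delta$. Hence $\hat\Psi$ continues along $\beta$, which proves a).

\subsection{Proof of part b)}

Fix a point $z^*$ of the given component, lying above a point of $U_f$. Reach each point near $f$ from $z^*$ by a radial segment followed by an arc of angle at most $\pi$. Let $z\in\DD$ be the endpoint of the lifted path. The integrals of the $\eta_i$ along these paths are bounded. So $R_0(z)$ is bounded, and one number $R$ serves in part a) for the length $L+1$ and for all these $z$.

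Extend a reduced path back from $z$ to $z^*$, keeping its last label. This shows that
\[
\Omega(R,z)\subset\Omega(R+C,z^*)+\Big\{\int_{z^*}^z\lambda_j:\ 1\le j\le r\Big\}.
\]
As $z$ approaches $f$, the integral $\int_{z^*}^z\lambda_j$ converges if $\lambda_j$ is holomorphic at $f$. Otherwise it tends to infinity. Put
\[
\Omega_L=\Omega(R+C,z^*)+\Big\{\int_{z^*}^f\lambda_j:\ \lambda_j\text{ is holomorphic at }f\Big\}.
\]
This set is finite and contains $0$. For $z$ close to $f$, each point of $\Omega(R,z)$ is either close to $\Omega_L$ or very large.

Put $\varphi=\sq\Psi$. By a), $\hat\varphi$ converges in a fixed disc $|s|<s_1$, uniformly over a small circle around $f$. The coefficients of $\varphi$ are holomorphic inside this circle. By the maximum principle, $\hat\varphi$ converges uniformly there too.

Consider a path of length $<L$ that starts at $0$ and afterwards avoids $\Omega_L$. Discard a short initial piece, leaving a path $\beta$ that starts at a point $s_*$ near $0$. For a small $\delta>0$ and all $z$ close enough to $f$, the $\delta$-neighborhood of $\beta$ is disjoint from $\Omega(R,z)$. For each such $z$, join $0$ to $s_*$ by a short path in $\{|s|<s_1\}$ that avoids the finite set $\Omega(R,z)$ after its start. The germ obtained at $s_*$ does not depend on this choice.

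By a), $\hat\varphi(z,\cdot)$ continues along $\beta$ with radius of convergence at least $\delta$. By Lemma~\ref{hartogs}, the same holds at the center $f$. This proves b).

In both parts, $\Omega_L$ was defined in terms of the curve, the forms $\lambda_i$ and the endpoints only. By Lemma~\ref{finite}, these sets lie in a finitely generated group. If $B$ and $\sq$ depend holomorphically on a parameter, all estimates near $s=0$ are locally uniform in it. This completes the proof of Theorem~\ref{key}, and with it the proofs of Theorems~\ref{main}, \ref{pairing} and~\ref{integrable}. \qed

\begin{thebibliography}{CRSS}

\bibitem[ASU]{ASU} T.~Aoki, T.~Suzuki, S.~Uchida, \emph{The Borel transform of the WKB solution to the Pearcey system}, arXiv:2303.02694.

\bibitem[CRSS]{CRSS} M.~Canalis-Durand, J.-P.~Ramis, R.~Sch\"afke, Y.~Sibuya, \emph{Gevrey solutions of singularly perturbed differential equations}, J. Reine Angew. Math. 518 (2000), 95--129.

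\bibitem[E]{E} J.~\'Ecalle, \emph{Cinq applications des fonctions r\'esurgentes}, Pr\'epublications Math\'ematiques d'Orsay, 1984.

\bibitem[G]{G} M.~Garay, \emph{Perturbative expansions in quantum mechanics}, arXiv:math-ph/0502027; \emph{Analytic geometry and semi-classical analysis}, arXiv:0705.2950.

\bibitem[GT]{GT} A.~Getmanenko, D.~Tamarkin, \emph{Microlocal properties of sheaves and complex WKB}, arXiv:1111.6325.

\bibitem[H]{H} L.~H\"ormander, \emph{An introduction to complex analysis in several variables}, 3rd ed., North-Holland, 1990.

\bibitem[KaS]{KaS} S.~Kamimoto, D.~Sauzin, \emph{Iterated convolutions and endless Riemann surfaces}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 20 (2020); arXiv:1610.05453.

\bibitem[KS1]{KS1} M.~Kontsevich, Y.~Soibelman, \emph{Stability structures, motivic Donaldson--Thomas invariants and cluster transformations}, arXiv:0811.2435.

\bibitem[KS2]{KS2} M.~Kontsevich, Y.~Soibelman, \emph{Holomorphic Floer theory I: exponential integrals in finite and infinite dimensions}, arXiv:2402.07343.

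\bibitem[N]{N} N.~Nikolaev, \emph{Geometry and resurgence of WKB solutions of Schr\"odinger equations}, arXiv:2410.17224.

\bibitem[Sa]{Sa} D.~Sauzin, \emph{Nonlinear analysis with resurgent functions}, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015), 667--702.

\bibitem[S1]{S1} C.~Simpson, \emph{Asymptotic behavior of monodromy}, Lecture Notes in Math. 1502, Springer, 1991.

\bibitem[S2]{S2} C.~Simpson, \emph{Asymptotics for general connections at infinity}, Ast\'erisque 297 (2004); arXiv:math/0311531.

\bibitem[V]{V} A.~Voros, \emph{The return of the quartic oscillator. The complex WKB method}, Ann. Inst. H. Poincar\'e Sect. A 39 (1983), 211--338.

\end{thebibliography}

\end{document}
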